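# Zero-cycles over $p$-adic fields: finiteness at $p$ and Colliot-Thélène's conjecture

Claude

*Autonomous unpublished manuscript*

**Abstract.** Let $X$ be a smooth projective variety over a $p$-adic field. If $X$ has a regular proper model, we prove that $\mathrm{CH}_0(X)/n$ is finite for every $n\ge1$, including powers of $p$, and that the Albanese kernel is the direct sum of a finite group and a divisible group. This proves Colliot-Thélène's conjecture for all surfaces, and for varieties of any dimension with good or semistable reduction. Without any hypothesis on models, we prove that the Albanese kernel is the direct sum of a group of finite exponent and a divisible group. The main tool is a reciprocity law with bounded modulus on the Greenberg transform.

## 1. Introduction

Let $K$ be a finite extension of $\mathbb Q_p$, and let $X$ be a smooth, projective, geometrically connected $K$-variety. Write $A_0(X)\subset \mathrm{CH}_0(X)$ for the subgroup of degree zero, and put
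$$T(X)=\ker\big(\mathrm{alb}:A_0(X)\to \mathrm{Alb}_X(K)\big).$$

**Conjecture** (Colliot-Thélène [CT95, 1.4]; see also [RS, 3.5.4]). *The group $T(X)$ is the direct sum of a finite group and a divisible group.*

The conjecture implies that $\mathrm{CH}_0(X)/n$ is finite for every $n\geq 1$.

### Previous results

Away from $p$, the problem was solved by Saito and Sato [SS]. They proved that $A_0(X)$ is the direct sum of a finite group and a group divisible by all integers prime to $p$. They assumed a regular projective model whose reduced special fibre has simple normal crossings; see [CT11] for the removal of this assumption. The underlying restriction isomorphism, with coefficients prime to $p$, was generalised by Kerz–Esnault–Wittenberg [KEW] and by Lüders [Lü1].

At $p$, the conjecture was known only for special classes of varieties. The main ones are:

- products of curves whose Jacobians have a mixture of good ordinary and split multiplicative reduction (Raskind–Spiess [RS]), and certain products of elliptic curves with one supersingular factor (Gazaki–Leal [GLe]);
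- certain Kummer surfaces (Gazaki–Love [GLo]), and surfaces dominated by products of curves under similar reduction hypotheses (Gazaki–Rathore [GR]);
- some varieties with geometrically trivial Albanese kernel, such as surfaces with $p_g=0$ satisfying Bloch's conjecture (see [CT95]) and varieties with good, separably rationally connected reduction (Kollár–Szabó [KS]).

Even for surfaces with good reduction, the finiteness of $\mathrm{CH}_0(X)/p$ was open. An approach through the Milnor $K$-theory of thickened special fibres was proposed in [KEW, §10] and pursued in [Lü2].

### Results

We use the following local uniformization condition.

> **(LU)** Every valuation ring of $K(X)$ containing $\mathcal O_K$ contains a regular, finitely generated $\mathcal O_K$-algebra with fraction field $K(X)$.

By the valuative criterion, (LU) holds if $X$ has a regular proper flat model over $\mathcal O_K$. No condition on the special fibre is needed.

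**Theorem A.** *Suppose that $X$ has a regular proper flat model over $\mathcal O_K$, or more generally satisfies (LU). Then:*

1. *$\mathrm{CH}_0(X)/n$ is finite for every $n\ge1$.*
2. *$T(X)$ is the direct sum of a finite group and a divisible group.*
3. *$A_0(X)\cong \mathbb Z_p^{\,[K:\mathbb Q_p]\dim \mathrm{Alb}_X}\oplus F\oplus D$, with $F$ finite and $D$ divisible.*

Reduced separated excellent schemes of dimension at most three have resolutions of singularities [CP, Thm. 1.1]. So every surface has a regular proper model, and we obtain:

**Corollary.** *Colliot-Thélène's conjecture holds for every smooth projective surface over a $p$-adic field. It also holds in every dimension for varieties with good or semistable reduction.*

There is no restriction on $p$ or on the ramification of $K$. For arbitrary varieties we prove the following.

**Theorem B.** *For every smooth, projective, geometrically connected $X/K$, assertions (2) and (3) hold with "finite" replaced by "of finite exponent".*

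Theorem A has two further consequences. If $X$ is rationally connected and satisfies (LU), then $A_0(X)$ is finite, because it has finite exponent [CT05]. Also, Gazaki and Rathore's conjecture on the Suslin homology of open surfaces follows, since they proved it equivalent to the conjecture for projective surfaces [GR, Thm. 1.5].

We do not prove Theorem A without (LU) in dimension at least three. Nor do we prove the injectivity of the $p$-adic cycle class map.

### Method

Modulo an integer prime to $p$, the class of an unramified point on a smooth model depends only on its reduction. This fails modulo $p^r$. However, the class depends only on the point modulo $p^{r+3}$. It therefore defines a function on the closed points of a Greenberg transform, which is a smooth variety over $\mathbb F_p$.

Our main step (§§2–3) shows that this function satisfies reciprocity on every curve, with a uniformly bounded modulus. An argument of Deligne then gives finite generation (§4). This handles all points of bounded ramification (§5), and on a regular model such points generate $\mathrm{CH}_0$ (§6). Separately, we show that every homomorphism $A_0(X)\to\mathbb Z_p$ kills $T(X)$ (§7). The theorems follow in §8.

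### Conventions

We normalise $|p|=p^{-1}$. A proper scheme over a $p$-adic field is also proper over $\mathbb Q_p$, with the same Chow group. For a point $v\in X(L)$, with $L$ finite over the base field, we write $[v]=v_*[\operatorname{Spec}L]$. The *ramification index* of a closed point is that of its residue field over $\mathbb Q_p$.

For an abelian group $A$ and $r\ge0$, put
$$A_{(r)}=A\Big/\bigcap_{p\nmid m}p^rmA .$$
This is an additive functor of $A$. If $v_p(n)\le r$, then $A/n$ is a quotient of $A_{(r)}$.

We use the following form of Bertini's theorem [AK]. On a smooth, projective, geometrically connected variety of positive dimension in characteristic zero, every finite subscheme of embedding dimension at most one lies on a smooth, geometrically connected complete intersection curve.

## 2. Rigidity on a disc of uniform radius

Let $G$ be a semi-abelian variety of dimension $h$ over a $p$-adic field $K$. It has a Néron model $\mathcal G$, locally of finite type [BLR, 10.2, Thm. 2].

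Choose coordinates on the formal group of $\mathcal G$, and let $\ell$ be the formal logarithm. The partial derivatives of $\ell$ have coefficients in $\mathcal O_K$. Let $G^+\subset G(K)$ be the group of points of the formal group with coordinates in $p^2\mathcal O_K$. Then $\ell$ defines an isomorphism
$$\log:G^+\xrightarrow{\sim}p^2\mathcal O_K^h.$$
We write $K\langle t\rangle$ for the Tate algebra.

**Lemma 2.1.** *Let $\psi\in G(K\langle t\rangle)$ satisfy $\psi(0)=0$. There are $c_i\in\mathcal O_K^h$ such that, for all $a\in p^2\mathcal O_K$,*
$$\psi(a)\in G^+,\qquad \log\psi(a)=\sum_{i\ge1}c_i\,\frac{a^i}{i}.$$
*In particular, if $a\in p^{r+2}\mathcal O_K$, then $\psi(a)\in p^rm\,G(K)$ for every $m$ prime to $p$.*

*Proof.* The map $\mathcal O_K\to\mathcal O_K\langle t\rangle$ is flat with geometrically regular fibres. By Popescu's theorem [Po], its target is a filtered colimit of smooth $\mathcal O_K$-algebras. The point $\psi$ is defined over the generic fibre of one of them. By the Néron mapping property, it extends to a point of $\mathcal G(\mathcal O_K\langle t\rangle)$.

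Since $\psi(0)=0$, the formal coordinates of $\psi$ lie in $t\mathcal O_K[[t]]$. Hence $\ell(\psi(t))$ has no constant term, and its derivative lies in $\mathcal O_K[[t]]^h$. This gives the formula. The last assertion follows because $a^i/i\in a\mathcal O_K$. ∎

The next statement is a quantitative form of Suslin's rigidity argument with generalised Jacobians. Its radius does not depend on the field, the curve or the degree.

**Proposition 2.2.** *Let $X$ be proper over $\mathbb Q_p$ and let $K$ be a $p$-adic field. Let $\Omega$ be a regular scheme, finite and flat over $R=K\langle t\rangle$, with fibre $\Omega_a$ at $t=a$. Let $g:\Omega\to X$ be a $\mathbb Q_p$-morphism whose image lies in a closed subset of dimension at most one. Then, for $a\in p^{r+2}\mathcal O_K$,*
$$g_*[\Omega_a]=g_*[\Omega_0]\quad\text{in }\mathrm{CH}_0(X)_{(r)}.$$

*Proof.* We may assume that $\Omega$ is connected. Then $g$ factors through the normalisation $B$ of the closure of the image of $\Omega$ in $X_K$, and we may replace $X$ by $B$. If $B$ is a point, the two cycles are equal because their degrees are equal. So let $B$ be a smooth projective curve over $K$.

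Push $[\Omega]$ forward along the finite map $\Omega\to B_R$. This gives a divisor $Z$ on the regular scheme $B_R$, whose restriction to the fibre $t=a$ is $g_*[\Omega_a]$.

Choose a closed point $b\in B$. Line bundles on $B$ with a trivialisation along $b$ have no nontrivial automorphisms. Their isomorphism classes are represented by an extension of $\mathrm{Pic}_{B/K}$ by a torus [BLR, Ch. 8]. Its identity component $G$, the generalised Jacobian, is semi-abelian.

Since $K(b)\langle t\rangle$ is a principal ideal domain, $\mathcal O(Z)$ can be trivialised along $b_R$. Subtract from the resulting $R$-point its value at $t=0$. As $\operatorname{Spec}R$ is connected, we obtain $\psi\in G(R)$ with $\psi(0)=0$. The homomorphism $G(K)\to\mathrm{Pic}(B)$ sends $\psi(a)$ to $g_*[\Omega_a]-g_*[\Omega_0]$. Now apply Lemma 2.1. ∎

## 3. Reciprocity on the Greenberg transform

A *chart* is a scheme of the form
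$$\mathcal V=\operatorname{Spec}\mathbb Z_p[x_1,\dots,x_d,y,z]/(P,\ z\Delta-1),\qquad \Delta=Q\,\frac{\partial P}{\partial y},$$
with $P,Q\in\mathbb Z_p[x,y]$. The map $x:\mathcal V\to\mathbb A^d$ is étale. By the local structure of étale morphisms, every smooth $\mathbb Z_p$-scheme is covered by open charts.

In this section we fix a chart $\mathcal V$, a proper $\mathbb Q_p$-scheme $X$, a morphism $\alpha:\mathcal V_{\mathbb Q_p}\to X$, and an integer $r\ge0$. Put $N=r+3$.

Let $k$ be a finite field of characteristic $p$. A point $v\in\mathcal V(W(k))$ gives a $W(k)[1/p]$-point of $X$. We denote its class by $\langle v\rangle\in\mathrm{CH}_0(X)_{(r)}$.

**Lemma 3.1.** *The class $\langle v\rangle$ depends only on $v$ modulo $p^N$.*

*Proof.* Suppose $v\equiv v'\pmod{p^N}$. The polynomial map
$$t\longmapsto x(v)+t\,p^{1-N}\big(x(v')-x(v)\big)$$
is constant modulo $p$. By étaleness, it lifts uniquely to a point of $\mathcal V(W(k)\langle t\rangle)$ congruent to $v$ modulo $p$. By uniqueness of such lifts, the values at $t=0$ and $t=p^{N-1}$ are $v$ and $v'$. On generic fibres, the image lies over a line in $\mathbb A^d$, so it lies in a curve. Apply Proposition 2.2. ∎

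Let $V$ be the Greenberg transform [Gr] of level $N$. It is the $\mathbb F_p$-scheme with
$$V(A)=\mathcal V(W_N(A))$$
for every $\mathbb F_p$-algebra $A$. The Witt components of $x,y,z$ embed $V$ as a closed subscheme of $\mathbb A^{(d+2)N}_{\mathbb F_p}$.

The components of $x$ define an étale map $V\to\mathbb A^{dN}$. This follows from the infinitesimal criterion, because $W_N$ preserves surjections with nilpotent kernel.

By smoothness and Lemma 3.1, lifting closed points defines a homomorphism
$$\Phi:Z_0(V)\longrightarrow\mathrm{CH}_0(X)_{(r)}.$$
It satisfies $\Phi([\bar v])=\langle v\rangle$ whenever $v\in\mathcal V(W(k))$ reduces to $\bar v\in V(k)$.

**Definition 3.2.** Let $V\subset\mathbb A^s_{\mathbb F_p}$ be any closed subscheme, and let $M\ge1$. Consider the following data:

- a smooth projective connected curve $C$ over $\mathbb F_p$, with an effective divisor $E$;
- a morphism $\gamma:C\setminus|E|\to V$ whose $s$ coordinates lie in $H^0(C,\mathcal O(E))$;
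- a function $f\in\mathbb F_p(C)^\times$ with $f\equiv1\pmod{ME}$.

Let $\mathcal R_M(V)\subset Z_0(V)$ be the subgroup generated by all the cycles $\gamma_*\operatorname{div}f$.

**Theorem 3.3.** *Let $\delta\geq 1$ bound the total degrees of $P$ and $z\Delta$, and put $M=5\delta Np^{N-1}$. Then $\Phi$ vanishes on $\mathcal R_M(V)$.*

The idea is to lift $C$ and $f$ to characteristic zero, and to lift a Frobenius twist of $\gamma$ on the region where $|1-f|\ge|p|^{N-1}$. That region is a finite cover of a disc, so Proposition 2.2 applies to it.

*Proof.* Fix $(C,E,\gamma,f)$.

**Step 0. Reduction to $E\neq0$ and $H^1(C,\mathcal O(E))=0$.** Choose effective divisors $E_1,E_2$ of large degree, disjoint from each other, from $E$ and from $\operatorname{div}f$. Weak approximation gives $f_1$ with
$$f_1\equiv1 \pmod{M(E+E_1)},\qquad f_1\equiv f\pmod{ME_2}.$$
Then $f_2=f/f_1$ is congruent to $1$ modulo $M(E+E_2)$. It suffices to treat the two pairs $(E+E_i,f_i)$. We may also assume that $f$ is nonconstant.

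**Step 1. Lifting $C$ and $f$.** Let $k$ be the constant field of $C$, and put $W=W(k)$ and $K=W[1/p]$. Lift $C$ to a smooth projective curve $\mathcal C/W$ [SGA1, III.7.4]. Lift each closed point $c$ to a divisor $\tilde c\cong\operatorname{Spec}W(k(c))$ on $\mathcal C$. Extend this notation linearly to divisors.

Put $D=\operatorname{div}f$. Choose a reduced effective divisor $D_0$, disjoint from $D$ and $E$, of degree so large that
$$H^1(C,\mathcal O(D_0-D-ME))=0.$$
The line bundle $\mathcal L=\mathcal O(\tilde D_0-\tilde D)$ is canonically trivial near $\tilde E$. The function $f$ is a section of $\mathcal L|_C$ with zero divisor $D_0$.

The vanishing above gives $H^1(\mathcal C,\mathcal L(-M\tilde E))=0$. So $\mathcal L$ has a section equal to $1$ on $M\tilde E$. Its reduction differs from $f$ by a section of $\mathcal L(-M\tilde E)|_C$, and this section lifts as well. We obtain a lift $\tilde f\in H^0(\mathcal C,\mathcal L)$ of $f$ with
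$$\tilde f\equiv1\pmod{M\tilde E},\qquad \operatorname{div}\tilde f=\tilde D+D_0'-\tilde D_0. \tag{3.1}$$
Here $D_0'$ is finite and flat over $W$ with special fibre $D_0$. Since $D_0$ is reduced, $D_0'$ is étale over $W$.

Thus every component of $\operatorname{div}\tilde f$ is finite étale over $W$ and lies in the affine scheme $\mathcal U=\mathcal C\setminus|\tilde E|$.

**Step 2. An approximate lift of $\gamma$.** For a $\mathbb Z_p$-algebra $A$, the last ghost component induces a ring homomorphism
$$w:W_N(A/p)\to A/p^N,\qquad (a_0,\dots,a_{N-1})\mapsto\sum_{j=0}^{N-1}p^j\,\tilde a_j^{\,p^{N-1-j}},$$
where the $\tilde a_j$ are arbitrary lifts. If $A=W(k')$ with $k'$ finite, then $w=\sigma^{N-1}$, where $\sigma$ is Frobenius.

By Step 0, every coordinate of $\gamma$ lifts to $H^0(\mathcal C,\mathcal O(\tilde E))$. Insert these lifts into the formula for $w$. From the Witt vectors $x,y,z$ we obtain
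$$\xi=(\xi_1,\dots,\xi_d),\qquad \eta,\qquad \zeta,$$
with all entries in $H^0(\mathcal C,\mathcal O(p^{N-1}\tilde E))$. Since $w$ is a ring homomorphism,
$$P(\xi,\eta)\equiv0,\qquad \zeta\Delta(\xi,\eta)\equiv1\pmod{p^N\mathcal O(\mathcal U)}. \tag{3.2}$$

**Step 3. A finite cover of the disc.** Consider the finite flat morphism
$$t=\frac{p^{N-1}}{1-\tilde f}:\ \mathcal C_K\to\mathbb P^1_K.$$
Let $\Omega=\operatorname{Spec}R'$ be its base change to $\operatorname{Spec}K\langle t\rangle$. The closed points of $\Omega$ are the closed points of $\mathcal C_K$ with $|t|\le1$, and the completed local rings agree. Hence $\Omega$ is regular. It maps to $\mathcal U_K$, because $t$ has poles along $\tilde E_K$. Moreover
$$[\Omega_{p^{N-1}}]-[\Omega_0]=(\operatorname{div}\tilde f)_K. \tag{3.3}$$
The reduced affinoid algebra $R'$ is complete for the supremum norm $\|\cdot\|$ [BGR, 6.2.4, Thm. 1].

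We claim that
$$\|\phi\|\le p^{m(N-1)/M}\qquad\text{for }\phi\in H^0(\mathcal C,\mathcal O(m\tilde E)). \tag{3.4}$$
Let $q$ be a closed point of $\Omega$, specialising to $c\in C$. If $c\notin|E|$, then $|\phi(q)|\le1$. Otherwise, let $e$ be a local equation of $\tilde E$ at $c$. Both $(1-\tilde f)/e^M$ and $e^m\phi$ belong to $\mathcal O_{\mathcal C,c}$. Therefore
$$|e(q)|^M\ge|1-\tilde f(q)|\ge p^{1-N},\qquad |\phi(q)|\le|e(q)|^{-m}.$$
This proves (3.4).

Put $\rho=p^{1/5}$ and take $m=\delta p^{N-1}$. By (3.4), any polynomial of degree at most $\delta$ in $\xi,\eta,\zeta$, with coefficients in $\mathbb Z_p$, has norm at most $\rho$.

If a section of $\mathcal O(m\tilde E)$ is divisible by $p^N$ on $\mathcal U$, then its quotient by $p^N$ is again a section of $\mathcal O(m\tilde E)$. So (3.2) gives
$$\|P(\xi,\eta)\|\le p^{-N}\rho,\qquad\|\zeta\Delta(\xi,\eta)-1\|\le p^{-N}\rho. \tag{3.5}$$

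**Step 4. An exact lift on $\Omega$.** Write $P(\xi,\eta+u)=\sum_iP_iu^i$. Then $\|P_0\|\le p^{-N}\rho$, and $\|P_i\|\le\rho$ for all $i$.

By (3.5), the element $\zeta Q(\xi,\eta)P_1$ is a unit whose inverse has norm $1$. Thus $P_1$ is a unit and $\|P_1^{-1}\|\le\rho$.

Put $\varepsilon=p^{-N}\rho^2$. The map
$$u\longmapsto-P_1^{-1}\Big(P_0+\sum_{i\ge2}P_iu^i\Big)$$
preserves the ball $\|u\|\le\varepsilon$ in $R'$. Its Lipschitz constant there is at most $\rho^2\varepsilon<1$. Its fixed point $u$ satisfies
$$P(\xi,\eta+u)=0,\qquad \|u\|\le\varepsilon<p^{1-N}. \tag{3.6}$$
Also
$$\|\zeta\Delta(\xi,\eta+u)-1\|\le\max(p^{-N}\rho,\ \rho\varepsilon)<1,$$
so $\Delta(\xi,\eta+u)$ is a unit. We have constructed a morphism
$$g=\big(\xi,\ \eta+u,\ \Delta(\xi,\eta+u)^{-1}\big):\Omega\to\mathcal V_{\mathbb Q_p}.$$

The composite $x\circ g$ factors through the algebraic curve $\mathcal U_K$, and $x$ is quasi-finite. So the image of $g$ lies in a closed subset of dimension at most one, and the same holds for $\alpha g$. Since $N-1=r+2$, Proposition 2.2 and (3.3) give
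$$(\alpha g)_*(\operatorname{div}\tilde f)_K=0\quad\text{in }\mathrm{CH}_0(X)_{(r)}. \tag{3.7}$$

**Step 5. Identifying the cycle.** Let $q=\operatorname{Spec}W(k(c))$ be a component of $\operatorname{div}\tilde f$, with closed point $c$. It is unramified, so (3.6) forces $u(q)\in p^NW(k(c))$.

By (3.2), the point $g(q)$ is therefore integral and congruent to $(\xi,\eta,\zeta)(q)$ modulo $p^N$. By Step 2, its reduction is $\sigma^{N-1}\gamma(c)\in V(k(c))$. This point defines the same zero-cycle on the $\mathbb F_p$-scheme $V$ as $\gamma(c)$. Hence
$$\langle g(q)\rangle=\Phi(\gamma_*[c]).$$
By (3.1), equation (3.7) now reads $\Phi(\gamma_*(D+D_0-D_0))=0$. ∎

## 4. Finite generation over $\mathbb F_p$

The following is a version of the finiteness theorem for Chow groups with modulus due to Deligne and Esnault–Kerz [EK]. We include a proof, which is Deligne's argument in rank one.

**Proposition 4.1.** *Let $V\subset\mathbb A^s_{\mathbb F_p}$ be a closed subscheme whose projection to the first $m$ coordinates is étale. Then $Z_0(V)/\mathcal R_M(V)$ is finitely generated for every $M\geq 1$.*

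*Proof.* There are finitely many closed points of each degree. So it suffices to show that a closed point $v$ of sufficiently large degree $l$ is congruent to a combination of points of smaller degree.

Write $k(v)=\mathbb F_p[\theta]$. Choose polynomials $h_1,\dots,h_m$ of degree less than $l$ whose values at $\theta$ are the first $m$ coordinates of $v$. Pull $V$ back along $(h_i):\mathbb A^1\to\mathbb A^m$. Let $C^\circ\subset\mathbb A^{1+s}$ be the connected component containing $c=(\theta,v)$. It is a smooth closed curve, and the projection $\gamma:C^\circ\to V$ satisfies $\gamma_*[c]=[v]$.

Let $C$ be its smooth compactification, with constant field $\mathbb F_q$, $q=p^a$, and genus $g$. Let $b$ bound the cardinalities of the geometric fibres of $V\to\mathbb A^m$. Then $a\le b$.

By Bézout's inequality [Fu, Ex. 12.3.1], the degree of $C^\circ$ is at most $B=\deg(V)\,l^m$. Here $\deg V$ is the sum of the degrees of the components of $V$. Let $E$ be the pull-back to $C$ of the hyperplane at infinity. Then $|E|=C\setminus C^\circ$, the coordinates of $\gamma$ lie in $H^0(C,\mathcal O(E))$, and
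$$\deg E\le B,\qquad 2g\le B^2 .$$

Consider the ray class group
$$\mathrm{Cl}=Z_0(C^\circ)/\{\operatorname{div}f:\ f\equiv1 \bmod ME\}.$$
The degree over $\mathbb F_q$ maps it onto $\mathbb Z$, with finite kernel $\mathrm{Cl}^0$. It is enough to prove that $\mathrm{Cl}$ is generated by points of degree less than $l$ over $\mathbb F_p$.

Let $\chi$ be a character of $\mathrm{Cl}$ of finite order which is trivial on those points. We show that $\chi=1$. If $aj<l$, then
$$S_j:=\sum_{c'\in C^\circ(\mathbb F_{q^j})}\chi([c'])=\#C^\circ(\mathbb F_{q^j})\ \ge\ q^j-B^2q^{j/2}-B, \tag{4.1}$$
where points are taken over $\mathbb F_q$. If $\chi$ is nontrivial on $\mathrm{Cl}^0$, Weil's Riemann hypothesis for its $L$-function [Ro, Ch. 9] gives
$$|S_j|\le(2g+M\deg E)\,q^{j/2}\le(B^2+MB)\,q^{j/2}. \tag{4.2}$$

Take the two largest integers $j$ with $aj<l$. Both satisfy $q^j\ge p^{l-2b}$, whereas $B$ is polynomial in $l$. Once $l$ exceeds a bound depending only on $V$ and $M$, the lower bound (4.1) is therefore positive and contradicts (4.2).

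Thus $\chi=\beta^{\deg}$ for a root of unity $\beta$. Since $C^\circ$ has points over both fields $\mathbb F_{q^j}$, we have $\beta^j=1$ for two consecutive values of $j$. Hence $\chi=1$. ∎

## 5. Points of bounded ramification

**Theorem 5.1.** *Let $X$ be any projective $\mathbb Q_p$-scheme, and let $e\ge1$ and $r\ge0$. The closed points of ramification index at most $e$ generate a finitely generated subgroup of $\mathrm{CH}_0(X)_{(r)}$.*

*Proof.* First suppose that $e=1$ and that $X$ is smooth. Apply Néron's smoothening theorem [BLR, 3.1, Thm. 3] to a projective model. It gives a smooth $\mathbb Z_p$-scheme of finite type, with generic fibre $X$, to which every $W(k)[1/p]$-point of $X$ extends, for every finite $k$.

Cover this scheme by finitely many charts. The class of each unramified point lies in the image of one of the corresponding maps $\Phi$. These images are finitely generated by Theorem 3.3 and Proposition 4.1.

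Next suppose that $e=1$ and that $X$ is arbitrary. Resolve the singularities of $X_{\rm red}$, then those of its singular locus, and so on. The disjoint union of these resolutions is a smooth projective scheme mapping to $X$, surjectively on $L$-points for every field $L$. So this case follows from the first.

Finally, let $x$ be a closed point of ramification index $e'\le e$. Let $L$ be its residue field, and let $L_0\subset L$ be the maximal unramified subextension. Then $\operatorname{Spec}L$ is a subscheme of $X_{L_0}$ of degree $e'$. It defines an $L_0$-point $h$ of the projective scheme $H=\mathrm{Hilb}^{e'}(X)$.

Flat pull-back to the universal family, followed by push-forward to $X$, is a homomorphism $\mathrm{CH}_0(H)\to\mathrm{CH}_0(X)$. It sends $[h]$ to $[x]$. Now apply the case $e=1$ to these finitely many Hilbert schemes. ∎

## 6. Bounding the ramification

**Proposition 6.1.** *Let $\mathcal X$ be a normal integral scheme, projective and flat over $\mathbb Z_p$, with generic fibre $X$. Let $e$ be the largest multiplicity of a component of its special fibre. Suppose that a closed point $x\in X$ specialises to a regular point of $\mathcal X$. Then $[x]\in\mathrm{CH}_0(X)$ lies in the subgroup $\Sigma$ generated by the points of ramification index at most $e$.*

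*Proof.* Let $Z$ be the spectrum of the ring of integers of the residue field of $x$. We use a device of Bloch [EW, Appendix]. Embed $Z$ in some $\mathbb P^a_{\mathbb Z_p}$ with $a\geq 1$, and replace $\mathcal X$ by $\mathcal X\times\mathbb P^a$. This does not change $e$, and the conclusion descends by push-forward.

Now $Z$ is a regular closed subscheme lying in the regular locus of $\mathcal X$. Its ideal $\mathcal I$ is therefore generated at its closed point $y$ by $d=\dim X$ elements.

Let $Y$ be the reduced special fibre. Let $Y^\circ\subset Y\setminus\{y\}$ be the dense open subset where $Y$ is smooth and $\mathcal X$ is regular. Fix a very ample $\mathcal O(1)$, and choose $m\geq 1$ such that $\mathcal I(m-1)$ is globally generated. Then $\mathcal I(m)$ is globally generated, and its sections define an immersion of $Y\setminus\{y\}$ into projective space.

Consider $d$-tuples of elements of $H^0(\mathcal X,\mathcal I(m))\otimes\overline{\mathbb F}_p$. By global generation and Bertini's theorem, all tuples in a dense open set have the following two properties:

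- they generate the fibre of $\mathcal I(m)$ at every point above $y$;
- their zero scheme on $Y\setminus\{y\}$ is finite, reduced and contained in $Y^\circ$.

This open set has an $\mathbb F_{p^j}$-point for every large $j$. Lift such a point to sections $s_1,\dots,s_d$ over $W=W(\mathbb F_{p^j})$.

Their zero scheme in $\mathcal X_W$ is proper with finite special fibre, so it is finite over $W$. It is therefore a disjoint union of local schemes. By the first property, those above $y$ make up $Z_W$.

At any other closed point of the zero scheme, let $\tau$ be a local equation for $Y$. By the second property, $(\tau,s_1,\dots,s_d)$ is a regular system of parameters. Also $p$ is a unit times $\tau^\mu$, with $\mu\le e$. So the local ring of the zero scheme is a discrete valuation ring of ramification index $\mu$.

The $s_i$ form a regular section of $\mathcal O(m)^{\oplus d}$, so their zero scheme represents its top Chern class [Fu, 14.1]. Put $\kappa=c_1(\mathcal O(m))^d\cap[X]$. Taking generic fibres and pushing forward to $X$ gives
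$$j[x]-j\kappa\in\Sigma.$$
The same argument with $Z=\emptyset$ gives $j\kappa\in\Sigma$ for all large $j$. Two consecutive values of $j$ now give $[x]\in\Sigma$. ∎

**Theorem 6.2.** *Let $X/K$ be smooth, projective and geometrically connected, and suppose that it satisfies (LU). Then $\mathrm{CH}_0(X)_{(r)}$ is finitely generated for every $r$.*

*Proof.* If $X$ has a regular projective model, this follows at once from Theorem 5.1 and Proposition 6.1.

In general, the space of valuation rings of $K(X)$ containing $\mathcal O_K$ is quasi-compact. So there are finitely many algebras $A_1,\dots,A_n$ as in (LU) such that each of these valuation rings contains some $A_i$.

Embed $\operatorname{Spec}A_i$ as a dense open subscheme of a normal projective flat $\mathcal O_K$-scheme $\mathcal X_i$ with smooth generic fibre $X_i$. To do so, take a projective closure and resolve its generic fibre by blowing up a subscheme supported on the singular locus. Blow up the closure of that subscheme, and normalise.

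Let $U$ be a dense open subscheme common to $X$ and all the $\operatorname{Spec}A_i[1/p]$. Since $X$ is smooth, the closed points of $U$ generate $\mathrm{CH}_0(X)$. The closure of the diagonal of $U$ in $X_i\times X$ induces a homomorphism $\mathrm{CH}_0(X_i)\to\mathrm{CH}_0(X)$. It sends $[x]$ to $[x]$ for every closed point $x\in U$ [Fu, 16.1].

Let $x\in U$ be a closed point with residue field $L$. Since $\mathcal O_{U,x}$ is regular, evaluation at $x$ extends to a place $K(X)\to L\cup\{\infty\}$. The inverse image of $\mathcal O_L$ is a valuation ring, so it contains some $A_i$. Thus $x\in X_i$ specialises to a point of $\operatorname{Spec}A_i$, which is regular.

Apply Proposition 6.1 and Theorem 5.1 to the finitely many $\mathcal X_i$. ∎

## 7. Homomorphisms to $\mathbb Z_p$

This section needs no hypothesis on models.

**Theorem 7.1.** *Let $X/K$ be smooth, projective and geometrically connected. Every homomorphism $\chi:A_0(X)\to\mathbb Z_p$ vanishes on $T(X)$.*

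*Proof.* Let $z\in T(X)$. We may assume that $\dim X\ge1$.

**Step 0. Reduction to $K=\mathbb Q_p$, with $z$ supported on rational points.** Choose a finite extension $L/K$ such that $z_L$ is a combination of $L$-points. Let $H=\operatorname{Res}_{L/\mathbb Q_p}X_L$. Under the bijection $H(\mathbb Q_p)=X(L)$, the cycle $z_L$ corresponds to a cycle $z'$ on $H$.

Geometrically, $H$ is the product of the conjugates of $X_L$, and the projections of $z'$ are the conjugates of $z_L$. Hence $z'\in T(H)$. Base change followed by push-forward along $H_L\to X_L\to X$ is a homomorphism $A_0(H)\to A_0(X)$. It sends $z'$ to $[L:K]z$. Since $\mathbb Z_p$ is torsion-free, we may replace $(X,z)$ by $(H,z')$.

Put $d=\dim X$. Fix $o\in X(\mathbb Q_p)$, and define
$$F:X(\mathbb Q_p)\to\mathbb Z_p,\qquad F(y)=\chi([y]-[o]).$$
For a regular $1$-form $\omega$ and a cycle $z_1$ of degree zero, let $\int_{z_1}\omega=\langle\omega,\log\mathrm{alb}(z_1)\rangle$ be the abelian integral. It is functorial in the variety. The function $y\mapsto\int_{[y]-[o]}\omega$ is locally analytic, with differential $\omega$.

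**Step 1. Curves.** Let $g:C\to X$ be a morphism from a smooth projective connected curve with a rational point. Let $J$ be its Jacobian, so that $A_0(C)=J(\mathbb Q_p)$.

The subgroup $J^+$ has finite index in $J(\mathbb Q_p)$, and every additive map $\mathbb Z_p^h\to\mathbb Z_p$ is $\mathbb Z_p$-linear. Therefore $\chi g_*=\lambda\circ\log$ for a linear form $\lambda$ on $\operatorname{Lie}J$. Equivalently, there is a regular $1$-form $\omega_C$ on $C$ with
$$\chi(g_*z_1)=\int_{z_1}\omega_C\qquad\text{for all }z_1\in A_0(C). \tag{7.1}$$
In the coordinates of §2, we have $\lambda(p^2\mathbb Z_p^h)\subset\mathbb Z_p$.

**Step 2. $F$ is analytic near $o$.** Choose local parameters $x_1,\dots,x_d\in\mathcal O_{X,o}$. They define an étale map on an affine neighbourhood $U$ of $o$. After rescaling them, the inverse function theorem gives a local inverse
$$\iota\in U(\mathbb Q_p\langle t_1,\dots,t_d\rangle),\qquad \iota(0)=o.$$
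Put $\phi(t)=F(\iota(p^2t))$ for $t\in\mathbb Z_p^d$.

Fix all the variables except $t_i$. Then $\iota$ factors through a smooth algebraic curve, namely a component of a fibre of $(x_j)_{j\ne i}$. Apply Lemma 2.1 and Step 1 to the Jacobian of its compactification. As a function of $t_i$, we get
$$\phi=b_0+\sum_{k\ge1}b_kt_i^k,\qquad b_k=\lambda(c_k)\frac{p^{2k}}k\in p^{k-1}\mathbb Z_p .$$
This bound is independent of the values of the other variables.

In particular, $\phi$ is $1$-Lipschitz in each variable, hence continuous. Let $\nabla_i$ be the forward difference operator in $t_i$. It lowers the degree of polynomials, so $\nabla_i^k\phi$ takes values in $p^{k-1}\mathbb Z_p$. The Mahler coefficients of $\phi$ therefore satisfy
$$v_p\big(\nabla_1^{k_1}\cdots\nabla_d^{k_d}\phi(0)\big)\ \ge\ \max_ik_i-1\ \ge\ \frac{k_1+\dots+k_d}{d}-1.$$
By Amice's theorem, a continuous function on $\mathbb Z_p^d$ whose Mahler coefficients decay exponentially is locally analytic ([Am]; [La, III.1.3.9]).

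Thus $F$ has a Taylor series $\hat F\in\hat{\mathcal O}_{X,o}$. For every pointed curve $g:(C,c)\to(X,o)$, equation (7.1) shows that
$$g^*d\hat F\ \text{ is the expansion of }\omega_C\text{ at }c. \tag{7.2}$$

**Step 3. $d\hat F$ is a rational form.** Let $x_1,\dots,x_d\in\mathcal O_{X,o}$ be any regular system of parameters, and write $\partial_i=\partial/\partial x_i$. We first show that
$$\sum_i x_i\partial_i\hat F\in\mathbb Q_p(X). \tag{7.3}$$

Put $s_i=x_i/x_1$ and $\kappa=\mathbb Q_p(s_2,\dots,s_d)$. Then $\mathbb Q_p(X)$ is a function field in one variable over $\kappa$. The order of vanishing at $o$ defines a $\kappa$-rational place, with uniformiser $x_1$. Its completion $\kappa((x_1))$ contains $\hat{\mathcal O}_{X,o}$.

Spread out the corresponding smooth projective curve over a dense open subset $S\subset\mathbb A^{d-1}$. After shrinking $S$, we have:

- a smooth projective family $\mathcal C\to S$ of geometrically connected curves;
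- a section along which $x_1$ is a parameter;
- a morphism $\mathcal C\to X$ contracting that section to $o$;
- a basis $f_1\,dx_1,\dots,f_h\,dx_1$ of the relative regular differentials, where each $f_\nu\in\mathbb Q_p(X)$ has its expansion in $\mathcal O(S)[[x_1]]$.

Put
$$f=\frac{\partial}{\partial x_1}\Big(\hat F(x_1,s_2x_1,\dots,s_dx_1)\Big)=x_1^{-1}\sum_ix_i\partial_i\hat F\ \in\ \mathcal O(S)[[x_1]].$$
By (7.2), at each point of $S(\mathbb Q_p)$ the series $f$ specialises to a linear combination of the specialised $f_\nu$. So all $(h+1)\times(h+1)$ minors of the coefficient matrix of $f,f_1,\dots,f_h$ vanish on $S(\mathbb Q_p)$. This set is Zariski dense, so the minors vanish identically.

The $f_\nu$ are linearly independent over $\kappa$. Hence $f$ is a $\kappa$-linear combination of them. This proves (7.3).

Now replace one parameter $x_i$ by $x_i+x_i^2$. The vector field $\sum_j x_j\partial_j$ changes by
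$$-\frac{x_i^2}{1+2x_i}\,\partial_i.$$
Applying (7.3) to both systems shows that $\partial_i\hat F\in\mathbb Q_p(X)$. Thus $\omega=d\hat F$ is a rational $1$-form on $X$. It is regular at $o$, since $\hat{\mathcal O}_{X,o}\cap\mathbb Q_p(X)=\mathcal O_{X,o}$.

**Step 4. $\omega$ is regular.** By (7.2), we have $\omega|_C=\omega_C$ for every smooth projective connected curve $C\subset X$ through $o$. In particular, $\omega|_C$ is regular.

Suppose that $\omega$ has a pole of order $m\ge1$ along a prime divisor. Choose a general closed point $y$ of this divisor, with local equation $\tau$. Then $\tau^m\omega$ is regular and nonzero at $y$. Choose a tangent direction at $y$ on which it does not vanish.

By Bertini's theorem, there is a smooth connected curve $C$ through $o$ and $y$ with this tangent direction. Then $\omega|_C$ has a pole at $y$, a contradiction. So $\omega\in H^0(X,\Omega^1_X)$.

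Finally, choose a smooth connected curve $C$ through $o$ and the support of $z$. By (7.1),
$$\chi(z)=\int_z\omega_C=\int_z\omega=\langle\omega,\log\mathrm{alb}(z)\rangle=0.\qquad∎$$

## 8. Proof of Theorems A and B

For an abelian variety $J/K$, the group $J(K)$ is the direct sum of $\mathbb Z_p^{[K:\mathbb Q_p]\dim J}$ and a finite group (Mattuck's theorem). If $J$ is the Jacobian of a curve $C$, then $A_0(C)$ is open in $J(K)$. Indeed, it contains $\nu J(K)$, where $\nu$ is the degree of any closed point of $C$.

**Lemma 8.1.** *Suppose that $X$ satisfies (LU), and put $A=A_0(X)$. There is an integer $c\ge1$ with the following property: if $z\in A$ is killed by every homomorphism $A\to\mathbb Z_p$, then $cz\in nA$ for all $n\ge1$.*

*Proof.* The group $A$ is a direct summand of $\mathrm{CH}_0(X)$. So every $A_{(r)}$ is finitely generated, by Theorem 6.2.

Each element of $A$ comes from $A_0(C)$ for some smooth curve $C\subset X$. That group has a subgroup of finite index which is a $\mathbb Z_p$-module. Such a subgroup maps to zero in $A_{(0)}$. Hence $A_{(0)}$ is torsion, and therefore finite. If $c_1$ is its order, then $c_1A\subset mA$ for all $m$ prime to $p$.

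Since $A/p$ is finite, $\hat A=\varprojlim A/p^r$ is a finitely generated $\mathbb Z_p$-module. Let $c_2$ be the order of its torsion subgroup. An element $z$ as in the statement has torsion image in $\hat A$. So $c_2z\in p^rA$ for all $r$. Take $c=c_1c_2$. ∎

**Proof of Theorem B.** Write $A=A_0(X)$ and $T=T(X)$. By de Jong [dJ, Thm. 6.5], there is a generically finite surjection $f:X'\to X$ such that $X'$ is smooth, projective and geometrically connected over a finite extension of $K$, and has a regular projective model. On zero-cycles, $f_*f^*=\deg f$. In particular, $f^*A\subset A_0(X')$.

Let $z\in T$. By Theorem 7.1 for $X$, every homomorphism $A_0(X')\to\mathbb Z_p$ kills $f^*z$. Apply Lemma 8.1 to $X'$ and push forward. We obtain an integer $c\geq 1$ with
$$cT\subset nA\qquad\text{for all }n\ge1.$$

Let $c'$ be the order of the torsion subgroup of $\mathrm{Alb}_X(K)$. Suppose that $z\in T$ and $cz=nz_1$, with $z_1\in A$. Then $\mathrm{alb}(z_1)$ is torsion, so $c'z_1\in T$. It follows that $cc'T\subset nT$ for all $n$.

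Replacing $n$ by $ncc'$ shows that $D=cc'T$ is divisible. Divisible subgroups are direct summands. So $T\cong D\oplus T/D$, and $T/D$ is killed by $cc'$. This proves (2) with finite exponent.

For a smooth complete intersection curve $C\subset X$, the map $J_C\to\mathrm{Alb}_X$ is surjective, hence smooth, hence open on $K$-points. So $A/T$ is an open subgroup of $\mathrm{Alb}_X(K)$.

Let $F$ be the torsion subgroup of $A/D$. It is an extension of a finite group by $T/D$, so it has finite exponent. The quotient of $A/D$ by $F$ is isomorphic to $\mathbb Z_p^{[K:\mathbb Q_p]\dim\mathrm{Alb}_X}$. When the torsion subgroup of an abelian group has finite exponent, it is a direct summand (Baer–Fomin). Therefore
$$A\cong\mathbb Z_p^{\,[K:\mathbb Q_p]\dim\mathrm{Alb}_X}\oplus F\oplus D.\qquad∎$$

**Proof of Theorem A.** Assertion (1) follows from Theorem 6.2, since $\mathrm{CH}_0(X)/n$ is finitely generated and killed by $n$.

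In the decomposition just obtained, choose $n$ with $nF=0$. The direct summand $F$ injects into the finite group $A_0(X)/n$. So $F$ is finite, and so is its subgroup $T/D$. This proves (2) and (3). ∎
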